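\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\BPn}{BP\langle n\rangle}
\newcommand{\sma}{\wedge}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{cons}[equation]{Construction}
\numberwithin{equation}{section}

\begin{document}

\title{The Multiplication on $BP\langle n\rangle$ at Odd Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every odd prime and every $n\geq 3$, no form of $BP\langle n\rangle$ is an
$E_{5}$ ring spectrum or an $E_{4}$ $MU$-algebra. In particular, the $E_{3}$
$MU$-algebra structures constructed by Hahn and Wilson are optimal.
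\end{abstract}

\maketitle

\section{Introduction}

An $E_{k}$ structure on a ring spectrum allows $k$ applications of $THH$, and
applications to algebraic $K$-theory often depend on how large $k$ can be
taken. Basterra and Mandell developed iterated $THH$ and the iterated bar
construction \cite{BM1} as tools for questions of this kind, and used them to
prove that $BP$ is an $E_{4}$ ring spectrum \cite{BM2}. The same question for
the truncations $\BPn$, the standard test objects for chromatic redshift, has
been harder. Hahn and Wilson \cite{HW} constructed a form of $\BPn$ that is an
$E_{3}$ $MU$-algebra, at every height and prime.

The known obstructions lie much higher. Lawson \cite{Lawson} at the prime $2$
and Senger \cite{Senger} at odd primes showed that $\BPn$ is not
$E_{2(p^{2}+2)}$ for $n\geq 4$. Senger also showed that for $p$ odd and
$n\geq 3$ there is no $E_{2p+3}$ map $MU\to\BPn$. These bounds grow with $p$,
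and they leave open the possibility that $\BPn$ becomes arbitrarily commutative
at large primes. We prove that it does not.

\begin{thm}\label{mainring}
Let $p$ be an odd prime and let $n\geq 3$. No form of $\BPn$ admits the
structure of an $E_{5}$ ring spectrum.
\end{thm}

Over $MU$ the obstruction appears one step earlier.

\begin{thm}\label{mainalg}
Let $p$ be an odd prime and let $n\geq 3$. No form of $\BPn$ admits the
structure of an $E_{4}$ $MU$-algebra.
\end{thm}

Together with the theorem of Hahn and Wilson, these give the following
corollary.

\begin{cor}
Let $p$ be an odd prime and let $n\geq 3$. Some form of $\BPn$ is an $E_{k}$
$MU$-algebra if and only if $k\leq 3$. The largest $k$ for which some form of
$\BPn$ is an $E_{k}$ ring spectrum is either $3$ or $4$.
\end{cor}

The hypothesis $n\geq 3$ cannot be dropped: the Adams summand $BP\langle
1\rangle$ is commutative, and $BP\langle 2\rangle$ has a commutative form at
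$p=3$ \cite{H-L}. We do not treat the prime $2$, and we do not determine whether
a form of $\BPn$ with $n\geq 3$ can be an $E_{4}$ ring spectrum without being an
$E_{4}$ $MU$-algebra.

The proofs study the failure of a complex orientation of $\BPn$ to satisfy
Ando's norm condition \cite{Ando,AHS} after mapping to Lubin--Tate theory. We
isolate two coefficients $\kappa_{2}$ and $\kappa_{3}$ of this failure and prove
contradictory statements about them. An Adem relation, applied to $v_{n}$, shows
that they cannot both be zero. On the other hand, an $E_{5}$ structure forces
both to be zero. For $\kappa_{3}$ this is not a formal consequence of the
definition, which involves a power operation that needs an $E_{7}$ structure. We
get at it by applying Rezk's logarithm \cite{Rezk} at height two to a relation
in the $BP$-cohomology of a product of projective spaces.

Several of these ideas have precedents. Johnson and Noel \cite{JN}, Lawson, and
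Senger use formal group formulas for power operations to obstruct multiplicative
structures. Ando, Hopkins, and Rezk \cite{AHR} use the logarithm to study
structured orientations. The relation in Lemma~\ref{lemrel} is a form of the
main relation in the Hopf ring of Ravenel and Wilson \cite{RW}. The first power
operation on $v_{j}$ (Lemma~\ref{lemfirst}) plays a central role in
\cite{Hahn} and \cite{HW}, and structured maps from $\BPn$ to Lubin--Tate theory
appear in \cite{BHLS}; see also \cite{Ramzi}. We include proofs of these last
two facts in the forms that we need.

\subsection*{Terminology}
Throughout, $p$ is an odd prime, $q=2p-2$, and $n\geq 3$. All spectra are
$p$-local, and ``commutative'' means $E_{\infty}$. We write $v_{j}$ for the
Hazewinkel generators and $I_{j}$ for the ideal $(p,v_{1},\dotsc,v_{j-1})$. A
\emph{form of $\BPn$} is a homotopy commutative ring spectrum $A$ with a map of
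homotopy ring spectra $BP\to A$ such that
\[
\bZ_{(p)}[v_{1},\dotsc,v_{n}]\to A_{*}
\]
is an isomorphism. We also allow $\bZ_{p}$ in place of $\bZ_{(p)}$, so the
theorems apply to $p$-completions. We write $x$ for the resulting $p$-typical
complex orientation of $A$, and of any ring spectrum under $A$, and we write
\[
\bar A=A_{*}/(p,v_{1})=\bF_{p}[v_{2},\dotsc,v_{n}].
\]

\subsection*{Outline}
Section~\ref{secmaps} maps $A$ to Lubin--Tate theories and reduces both theorems
to a single statement, Theorem~\ref{thmkey}. Section~\ref{secpow} defines
$\kappa_{2}$ and $\kappa_{3}$ and proves the Adem relation, which we use in
Section~\ref{secnonzero} to show that they are not both zero.
Section~\ref{seclog} contains two calculations with the logarithm.
Section~\ref{seczero} applies them to complete the proof of
Theorem~\ref{thmkey}.

\section{Maps to Lubin--Tate Theories}\label{secmaps}

In this section, we turn the hypothesis of either main theorem into an $E_{5}$
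orientation of a commutative ring spectrum. Let $A$ be a form of $\BPn$, and let
$E$ be the Lubin--Tate theory of height $n$ over $\bar\bF_{p}$. We use two
theorems of Burklund, Schlank, and Yuan. There is a commutative map $MU\to E$
\cite[Theorem~G]{BSY}; we fix one. Every non-zero $T(h)$-local commutative ring
spectrum has a commutative map to a Lubin--Tate theory of height $h$ over an
algebraically closed field \cite[Theorem~D]{BSY}.

We begin with an observation about any map of ring spectra $A\to E$. Up to
powers of a periodicity element, the images of $p,v_{1},\dotsc,v_{n-1}$ form a
regular system of parameters for $E_{0}$, and the image of $v_{n}$ is a unit. A
monomial of given degree is determined by its exponents in
$v_{1},\dotsc,v_{n-1}$. Looking at terms of lowest order, we see that
\begin{equation}\label{eqinj}
A_{*}/I_{j}\to E_{*}/I_{j}\quad\text{is injective for }1\leq j\leq n.
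\end{equation}
The case $j=1$ implies that $A_{*}\to E_{*}$ is injective.

\begin{prop}\label{propE}
If $A$ is an $E_{k}$ ring spectrum with $k\geq 3$, there is an $E_{k}$ map
$\phi\colon A\to E$. If $A$ is an $E_{k}$ $MU$-algebra, we can choose $\phi$ so
that the composite $MU\to A\to E$ is homotopic to an $E_{k+1}$ map.
\end{prop}

\begin{proof}
Let $T=L_{K(n)}(E\sma A)$, an $E_{k}$ $E$-algebra. Since $E$ is Landweber exact,
\[
E_{*}A=E_{*}\otimes_{MU_{*}}MU_{*}MU\otimes_{MU_{*}}A_{*}
\]
is flat over $A_{*}$. The generators of $I_{n}$ therefore act as a regular
sequence, and $\pi_{*}T$ is the $I_{n}$-adic completion of $E_{*}A$. The ring
$\pi_{0}T/I_{n}$ classifies isomorphisms between two formal groups of height
exactly $n$. By Lazard's theorem, it is non-zero and is a filtered colimit of
finite products of copies of $\bar\bF_{p}$.

Choose a maximal ideal of this ring, and lift the idempotents outside it to
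$\pi_{0}T$. Invert these lifts and $K(n)$-localize, obtaining an $E_{k}$
$E$-algebra $T'$. The unit $E\to T'$ is an equivalence modulo $I_{n}$, hence an
equivalence. We take $\phi$ to be $A\to T'\simeq E$.

If $A$ is an $E_{k}$ $MU$-algebra, then $T'$ is an $E_{k}$ algebra over $E\sma
MU$. The structure map then factors through an $E_{k+1}$ map from $E\sma MU$ to
the $E_{k}$ center of $T'$ in $E$-modules \cite[\S5.3]{HA}. Since $T'$ is the
unit $E$-module, this center is $E$.
\end{proof}

Our calculations take place at height two.

\begin{prop}\label{propR}
Given $\phi\colon A\to E$, there is a commutative map $E\to R$ to a Lubin--Tate
theory of height $2$ over an algebraically closed field such that $\bar A\to\bar
R=R_{*}/(p,v_{1})$ is injective.
\end{prop}

\begin{proof}
Invert in $E$ all homogeneous elements of $A_{*}$ outside $(p,v_{1})$; these
include $v_{2}$. By \eqref{eqinj}, they are non-zero in the domain
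$E_{*}/(p,v_{1})$, so the resulting commutative ring spectrum has non-zero
$K(2)$-localization. Now apply \cite[Theorem~D]{BSY}.
\end{proof}

We need a replacement for $MU$ that can be mapped to $A$ without obstruction.

\begin{cons}\label{consX}
Let $BP\to ku$ be the ring map that classifies the $p$-typicalization of the
multiplicative group; it sends $v_{j}$ to zero for $j\geq 2$. Let
$X=\Omega^{\infty}\Sigma^{q}BP$. Composing with the $(p-1)$-st power of the Bott
map gives an infinite loop map $X\to BU_{(p)}$. We write $MX$ for its Thom
spectrum, a commutative ring spectrum with a commutative map $MX\to MU$.
\end{cons}

For an $E_{5}$ ring spectrum $B$, the $E_{5}$ maps $MX\to B$ correspond to the
based sections of a fibration over $B^{5}X$ with fiber $B^{5}SL_{1}B$, naturally
in $B$ \cite{AB,CM}. When $B$ is commutative, this is a principal fibration
under the infinite loop space $B^{5}SL_{1}B$. In particular, two $E_{5}$ maps
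$MX\to B$ then differ by a based map $B^{5}X\to B^{5}SL_{1}B$.

\begin{prop}\label{proporient}
If $A$ is an $E_{5}$ ring spectrum, there is an $E_{5}$ map $MX\to A$.
\end{prop}

\begin{proof}
By Wilson's theorem \cite{Wilson}, the integral homology of
$B^{5}X=\Omega^{\infty}\Sigma^{2p+3}BP$ is free and of finite type over
$\bZ_{(p)}$. We construct a section by induction up the fiberwise Postnikov
tower. Each obstruction lies in a group $H^{k+6}(B^{5}X;A_{k})$, and the map
$\phi$ of Proposition~\ref{propE} embeds this group in the torsion-free group
$H^{k+6}(B^{5}X;E_{k})$.

The commutative map $MX\to MU\to E$ trivializes the fibration for $E$. The image
of the obstruction is therefore pulled back from a $k$-invariant of the spectrum
$\Sigma^{5}sl_{1}E$. The $k$-invariants of a spectrum are rationally trivial, so
the obstruction is zero.
\end{proof}

The remainder of the paper proves the following theorem.

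\begin{thm}\label{thmkey}
Let $A$ be a form of $\BPn$ with an $E_{3}$ structure, and let $\phi\colon A\to
E$ be an $E_{3}$ map. There is no $E_{5}$ map $MX\to E$ whose underlying map of
spectra factors through $\phi$.
\end{thm}

\begin{proof}[Proof of Theorems~\ref{mainring} and~\ref{mainalg}]
If $A$ is an $E_{5}$ ring spectrum, Propositions~\ref{propE}
and~\ref{proporient} give an $E_{5}$ map $MX\to A\to E$. If $A$ is an $E_{4}$
$MU$-algebra, Proposition~\ref{propE} makes $MX\to MU\to A\to E$ an $E_{5}$ map.
Either one contradicts Theorem~\ref{thmkey}.
\end{proof}

From now on we fix $A$ and $\phi$ as in Theorem~\ref{thmkey} and $R$ as in
Proposition~\ref{propR}, and we regard $\bar A$ as a subring of $\bar R$.

\section{Power Operations}\label{secpow}

In this section, we set up the power operations associated to the orientation
$x$ and prove the relations that we need. We refer to \cite{Ando,AHS} for the
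general theory.

Let $T$ be $E$ or $R$, with formal group $G$ and formal group law $F$. We have
$T^{*}(BC_{p})=T_{*}[[\beta]]/[p](\beta)$. Since $F$ is $p$-typical,
$[\omega](\beta)=\omega\beta$ for each $(p-1)$-st root of unity $\omega$, and
\[
\langle p\rangle=[p](\beta)/\beta=p+(1-p^{p-1})v_{1}b+\dotsb
\]
is a power series in $b=\beta^{p-1}$. The ring $S=T_{*}[[b]]/\langle p\rangle$
is the quotient of $T^{*}(B\Sigma_{p})$ by the transfer. It is finite and free
over $T_{*}$ and carries the universal subgroup $H<G$ of order $p$, whose
non-zero points are the $\omega\beta$.

The commutative structure on $T$ and the Thom isomorphism for $x$ define the
total power operation
\[
P\colon T^{2*}(Y)\to S\otimes_{T_{*}}T^{*}(Y),
\]
a natural ring homomorphism with $P(a)\equiv a^{p}$ modulo $b$. The Euler class
of the reduced regular representation is $\prod\omega\beta=-b$. Thus, for the
generator $\eps$ of $\tilde T^{2j}(S^{2j})$, we have $P(\eps)=(-b)^{j}\eps$.

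The class $P(x)\in S[[x]]$ is a coordinate on $G/H$, and so is the norm
\[
\nu(x)=\prod_{t\in H}(x+_{F}t).
\]
Both have linear term $-bx$, both reduce to $x^{p}$ modulo $b$, and both commute
with multiplication by $\omega$. It follows that
\begin{equation}\label{eqdefect}
P(x)=\nu\cdot\Delta,\qquad
\Delta=1+\kappa\,\nu^{p-1}+O(b\,\nu^{2p-2}),
\end{equation}
where $\Delta$ is a power series in $\nu^{p-1}$ and $\kappa\in bS$. Ando's norm
condition is the equation $\Delta=1$.

Now take $T=R$. The quotient $V=R_{*}/v_{1}$ is a Laurent polynomial ring over a
ring of Witt vectors, and $v_{2}$ is a unit in it. Over $V$, the law $F$ is
additive below total degree $p^{2}$, and $S/v_{1}=V[b]$ is a totally ramified
extension of degree $p+1$ with uniformizer $b$, in which
\begin{equation}\label{eqram}
p=-v_{2}b^{p+1}+O(b^{2p+2}).
\end{equation}
In particular $S/(v_{1},b^{4})=\bar R[b]/b^{4}$. For $h\in S$ and $i\leq 3$, we
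write $[b^{i}]h\in\bar R$ for the coefficient of $b^{i}$ in this quotient.

\begin{defn}
Let $P_{i}(a)=[b^{i}]P(a)$ and $\kappa_{i}=[b^{i}]\kappa$.
\end{defn}

We next consider the first operation, which is already defined on $A_{*}$.

\begin{lem}\label{lemfirst}
For $a\in A_{*}$ there is an element $Qa\in A_{*}$ such that $P(a)\equiv
a^{p}+(Qa)b$ modulo $b^{2}$. We can take $Qp=-v_{1}$. For $1\leq j<n$, if
$a\equiv\pm v_{j}$ modulo $I_{j}$, then $Qa\equiv\mp v_{j+1}$ modulo $I_{j+1}$.
\end{lem}

\begin{proof}
Let $C$ be the space of unordered configurations of $p$ points in
$\mathbb{R}^{3}$. Its $p$-local homology is that of $B\Sigma_{p}$ through degree
$q$ and is zero above \cite{Cohen}, so $A^{*}(C)=A_{*}[b]/(b^{2},pb)$. The
$E_{3}$ structure on $A$ defines a power operation with values in this ring,
compatible with $\phi$. This gives $Qa$. The formula for $Qp$ follows from
$P(p)=p$ and $\langle p\rangle=0$.

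For the last statement, take $T=E$ and work modulo $(I_{j+1},b^{2})$. By
induction on $j$, the operation $P$ sends $I_{j}$ to zero. Writing $[p](x)=\sum
c_{i}x^{i}$, naturality for the $p$-th power map of $\CP^{\infty}$ gives
\[
\sum P(c_{i})P(x)^{i}=P(x)\circ[p].
\]
We compare coefficients of $x^{p^{j+1}}$. On the right we get $-bv_{j+1}$. On
the left, the terms with $i<p^{j}$ vanish because $c_{i}\in I_{j}$, and the
terms with $i>p^{j}$ have order in $x$ at least $pi-(p-1)>p^{j+1}$. The
remaining term contributes $P(v_{j})=(Qv_{j})b$. The statement now follows from
\eqref{eqinj}.
\end{proof}

Set $w_{1}=v_{1}$ and $w_{j+1}=Qw_{j}$ for $1\leq j\leq n$. By the lemma,
$w_{1},\dotsc,w_{n}$ are polynomial generators of $A_{*}$, and $w_{2}=-v_{2}$ in
$\bar A$. The element $w_{n+1}$ is a polynomial in these generators. The
following Adem relation controls the higher operations on the $w_{j}$.

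\begin{lem}\label{lemadem}
Let $a\in R_{2d}$ with $d\geq 0$, and let $a_{1}\in R_{*}$ satisfy $P(a)\equiv
a^{p}+a_{1}b$ modulo $b^{2}$. Then in $\bar R$,
\begin{align*}
P_{2}(a_{1})&=-v_{2}a^{p^{2}-p}a_{1}+d\,a^{p^{2}}\kappa_{2},\\
P_{3}(a_{1})&=-v_{2}a^{p^{2}-p}P_{2}(a)+\tfrac12v_{2}a^{p^{2}-2p}a_{1}^{2}
+\eta\,P_{2}(a)^{p}+d\,a^{p^{2}}\kappa_{3},
\end{align*}
where $\eta=2$ if $p=3$ and $\eta=0$ otherwise.
\end{lem}

\begin{proof}
Write $P(a)$ as a finite sum $\sum a_{i}b^{i}$ with $a_{0}=a^{p}$ and $a_{1}$ as
given. Apply the power operation twice to the degree zero class $\eps a\in\tilde
R^{0}(S^{2d})$, and map the result to the ring of level $p$ structures
$(\beta,\gamma)$ on $G$. We get $\eps$ times
\[
(be)^{d}Z,\qquad\text{where}\quad Z=\sum P(a_{i})e^{i},\quad
e=\bigl(\nu(\gamma)\Delta(\gamma)\bigr)^{p-1}.
\]
This iterated operation is restricted from $\Sigma_{p^{2}}$, so it is invariant
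under $GL_{2}(\bF_{p})$ and lies in $R_{*}$. Up to sign, $b\,\nu(\gamma)^{p-1}$
is the product of the non-zero points of $G[p]$, which is a unit multiple of $p$
in $R_{*}$. Specializing to a finite extension of $V$ in which $G[p]$ splits, we
conclude that
\begin{equation}\label{eqinv}
\Delta(\gamma)^{d(p-1)}Z\in V.
\end{equation}

We expand this modulo $b^{p+4}$, noting that $2p+1\geq p+4$. By \eqref{eqram}
and its analogue for $\gamma$, we have $\gamma=\zeta\beta(1+O(b^{p+1}))$ for a
$(p^{2}-1)$-st root of unity $\zeta$ with $\zeta^{p-1}\neq 1$. Since $F$ is
additive below degree $p^{2}$,
\[
\nu(\gamma)^{p-1}=b^{p}(\zeta^{p}-\zeta)^{p-1}+O(b^{2p+1})=-b^{p}+O(b^{2p+1}).
\]
Then \eqref{eqdefect} gives $\Delta(\gamma)=1-b^{p}\kappa+O(b^{2p+1})$ and
$e=-b^{p}+O(b^{2p+1})$. Thus \eqref{eqinv} is congruent to
\[
P(a)^{p}-b^{p}P(a_{1})+a_{2}^{p}b^{2p}+d\,a^{p^{2}}b^{p}\kappa .
\]
By the multinomial theorem and \eqref{eqram}, $P(a)^{p}$ is congruent to
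\[
a^{p^{2}}+a_{1}^{p}b^{p}+a_{2}^{p}b^{2p}
-v_{2}b^{p+1}\Bigl(a^{p^{2}-p}a_{1}b
+\bigl(a^{p^{2}-p}a_{2}-\tfrac12a^{p^{2}-2p}a_{1}^{2}\bigr)b^{2}\Bigr).
\]
The terms $a_{1}^{p}b^{p}$ cancel, and the terms in $b^{0}$ and $b^{p+1}$ are
congruent to elements of $V$. Homogeneous elements of $V$ have $b$-adic
valuation divisible by $p+1$. The coefficients of $b^{p+2}$ and $b^{p+3}$
therefore vanish modulo $p$, and these are the two stated equations. The terms
in $b^{2p}$ contribute only when $2p=p+3$.
\end{proof}

Applying the lemma with $a=p$ and with $a=w_{1}$, both of which are zero in
$\bar R$, we obtain
\begin{equation}\label{eqlow}
P(w_{1})=w_{2}b\quad\text{in }\bar R[b]/b^{4},\qquad P_{2}(w_{2})=0.
\end{equation}

\section{Non-Vanishing of the Defect}\label{secnonzero}

In this section we prove the first of the two contradictory statements. It uses
only the $E_{3}$ structure on $A$, and it is where the hypothesis $3\leq
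n<\infty$ does its main work.

\begin{thm}\label{thmnonzero}
At least one of $\kappa_{2}$ and $\kappa_{3}$ is non-zero.
\end{thm}

\begin{proof}
Suppose that both are zero. Starting from \eqref{eqlow} and applying
Lemma~\ref{lemadem} inductively, we see that $P_{i}(w_{j})\in\bar A$ for $i\leq
3$. Thus $P$ induces a ring homomorphism
\[
A_{*}\to\bar A[b]/b^{4}.
\]
Write $f=w_{n+1}$. Lemma~\ref{lemadem} with $a=w_{n-1}$ gives
$P_{2}(w_{n})=-v_{2}w_{n-1}^{p^{2}-p}w_{n}$, and with $a=w_{n}$ it then gives
\begin{equation}\label{eqcontra}
P_{3}(f)=v_{2}^{2}w_{n-1}^{p^{2}-p}w_{n}^{p^{2}-p+1}
+\tfrac12v_{2}w_{n}^{p^{2}-2p}f^{2}+\eta\,P_{2}(w_{n})^{p}.
\end{equation}
We define the \emph{length} of a monomial in the $w_{j}$ to be its number of
factors. Since $n\geq 3$, the first term on the right of \eqref{eqcontra} is a
non-zero monomial of $\bar A=\bF_{p}[w_{2},\dotsc,w_{n}]$, of length
\[
L=2p^{2}-2p+3.
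\]
We show that every other monomial in \eqref{eqcontra} is longer, which is a
contradiction.

A monomial $w_{j_{1}}\dotsb w_{j_{s}}$ of $f$ has degree $2p^{n+1}-2$, so
\begin{equation}\label{eqdigits}
p^{j_{1}}+\dotsb+p^{j_{s}}=p^{n+1}+s-1,\qquad 1\leq j_{i}\leq n.
\end{equation}
Hence $s>1$ and $s\equiv 1$ modulo $p$. If $w_{1}$ does not occur, then $s\equiv
1$ modulo $p^{2}$. The image of $f$ in $\bar A$ therefore consists of monomials
of length at least $p^{2}+1$, and the second term on the right of
\eqref{eqcontra} has length at least $3p^{2}-2p+3$. The third term occurs only
for $p=3$, where it has length $24$ and $L=15$.

For the left side, consider a monomial $m$ of $f$ of length $s$. In $P(w_{j})$,
the constant term is $w_{j}^{p}$ and the coefficient of $b$ has length at least
one. It follows that $P_{3}(m)$ has length at least $p(s-3)+3$, which exceeds
$L$ when $s\geq 3p+1$. Two values of $s$ remain.

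If $s=p+1$, then \eqref{eqdigits} forces $m=w_{1}w_{n}^{p}$. By \eqref{eqlow},
$P(m)=w_{2}w_{n}^{p^{2}}b$, and so $P_{3}(m)=0$.

If $s=2p+1$, then \eqref{eqdigits} shows that the exponent of $w_{1}$ is $2$ or
$p+2$. In the second case $P(m)=0$ by \eqref{eqlow}. In the first case, the
remaining $2p-1$ powers of $p$ have sum $p^{n+1}$. The smallest of them must
occur exactly $p$ times. Merging these, we get $p$ powers of $p$, each at most
$p^{n}$, with sum $p^{n+1}$. Thus $m=w_{1}^{2}w_{n-1}^{p}w_{n}^{p-1}$ and
\[
P_{3}(m)=-w_{2}^{2}w_{n-1}^{p^{2}}w_{n}^{p^{2}-2p}f,
\]
which has length at least $3p^{2}-2p+3$.
\end{proof}

\section{The Logarithm at Height Two}\label{seclog}

In this section, we show how to recover $\kappa_{2}$ and $\kappa_{3}$ from a
stable operation on units. Rezk \cite[Theorem~1.11]{Rezk} constructs a map of
spectra $\ell\colon gl_{1}R\to R$ whose effect on a unit $z\in R^{0}(Y)$, for a
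finite complex $Y$, is
\begin{equation}\label{eqrezk}
\ell(z)=\frac1p\log\frac{z^{p}\,\psi_{G[p]}(z)}{\prod_{H}\psi_{H}(z)}.
\end{equation}
Here $H$ runs over the $p+1$ subgroups of order $p$, the operation $\psi_{H}$ is
the specialization of $P$ at $H$, and $\psi_{G[p]}$ is the ring operation
associated to the subgroup $G[p]$. The operation $\psi_{G[p]}$ sends a
coordinate on $G$ to a coordinate on $G/G[p]$, that is, to a unit multiple of
$[p](x)$.

Summation over $H$ is the trace from $S$ to $R_{*}$. We need its leading term.

\begin{lem}\label{lemtrace}
For $h\in S/v_{1}$, the trace $\Tr(b^{p-2}h)\in V$ is divisible by $p$, and
\[
\tfrac1p\Tr(b^{p-2}h)\equiv-v_{2}^{-1}[b^{3}]h\pmod p.
\]
\end{lem}

\begin{proof}
By \eqref{eqram}, there is a uniformizer $b'=b(1+O(b^{p+1}))$ with
$v_{2}(b')^{p+1}=-p$. The trace of $(b')^{k}$ is zero unless $p+1$ divides $k$.
It is $-(p+1)p/v_{2}$ for $k=p+1$, and it is divisible by $p^{2}$ for larger
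$k$. Expand $b^{p-2}h$ in powers of $b'$, noting that $p-2\geq 1$.
\end{proof}

We also record the following congruences:
\begin{align}
x+_{F}t&\equiv x+t&&\text{modulo }(p,v_{1},x^{p}),\notag\\
[p](x)&\equiv v_{2}x^{p^{2}}+v_{3}x^{p^{3}}&&\text{modulo }(p,v_{1},x^{p^{3}+1}),
\label{eqpseries}\\
P(x)\equiv\nu&\equiv x^{p}-bx&&\text{modulo }(v_{1},b^{4},x^{p+1}).
\label{eqPx}
\end{align}
The first holds because the invariant differential of $F$ is $dx$ modulo
$(p,v_{1})$, and the third follows from the first and \eqref{eqdefect}. In
addition, since $P(x)\equiv x^{p}$ modulo $b$ and $P(x)$ is divisible by $x$,
\begin{equation}\label{eqorder}
[b^{j}]P(x)^{i}\text{ has order in $x$ at least }pi-j(p-1).
\end{equation}

For the rest of the paper, let
\[
Y_{0}=S^{2p-4}\sma\CP^{p^{3}},
\]
and let $\eps$ be the generator of the cohomology of $S^{2p-4}$. Every element
of $\tilde R^{0}(Y_{0})$ has the form $\eps g$ for a unique polynomial $g$ in
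$x$ without constant term. Since $p$ is odd, $\eps^{2}=0$.

\begin{lem}\label{lemlinear}
If $\eps g\in\tilde R^{0}(Y_{0})$ and $x^{m}$ divides $g$, then
\[
\ell(1+\eps g)\equiv\eps\bigl(g-v_{2}^{-1}[b^{3}]P(g)\bigr)
\quad\text{modulo }(p,v_{1},x^{mp^{2}}).
\]
\end{lem}

\begin{proof}
Because $\eps^{2}=0$, formula \eqref{eqrezk} becomes
\[
\ell(1+\eps g)=\eps g-\tfrac1p\eps\Tr\bigl((-b)^{p-2}P(g)\bigr)
+\tfrac1p\psi_{G[p]}(\eps g).
\]
Lemma~\ref{lemtrace} evaluates the second term. The operation $\psi_{G[p]}$
acts on $\tilde R^{0}(S^{2p-4})$ with a factor of $p^{p-2}$, so the third term is
an integral multiple of $\eps[p](x)^{m}$. It is zero modulo
$(p,v_{1},x^{mp^{2}})$.
\end{proof}

Let $x_{\infty}$ be the complex orientation given by the commutative map $MU\to
E\to R$. The ratio of the Thom classes for $x$ and for $x_{\infty}$ is an
exponential characteristic class $\delta$, whose value on the canonical line
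bundle $\mathcal L$ is the power series $\delta(x)=x/x_{\infty}$. Let $y\in
BP^{2}(\CP^{\infty})$ denote the orientation class. The class $\eps y\in
BP^{q}(Y_{0})$ defines a map $Y_{0}\to X$, and so a virtual bundle on $Y_{0}$.
We write $\delta(\eps y)$ for the value of $\delta$ on this bundle.

\begin{lem}\label{lemdelta}
We have
\[
\ell(\delta(\eps y))\equiv\pm\eps\,v_{2}^{-1}(\kappa_{3}x^{p}-\kappa_{2}x)
\quad\text{modulo }(p,v_{1},x^{p+1}).
\]
\end{lem}

\begin{proof}
Let $\lambda(x)=\ell(\delta(x))$, and let $\partial$ be the invariant derivation
of $G$ with $(\partial x)(0)=1$. The operation $\ell\circ\delta$ is additive and
natural, and tensor product of line bundles corresponds to $+_{F}$. Its value on
the product of $\mathcal L-1$ with $p-2$ Bott classes is therefore $\pm\eps$
times $\partial^{p-2}\lambda$, with the constant term removed.

We compute $\lambda$ from \eqref{eqrezk}. The orientation $x_{\infty}$ satisfies
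Ando's norm condition because it comes from a commutative map \cite{Ando,AHS}.
Together with \eqref{eqdefect}, this shows that up to a constant factor,
\[
\psi_{H}(\delta)=\Delta_{H}\cdot\prod_{t\in H}\delta(x+_{F}t).
\]
The product over all $H$ of the second factors is $\delta^{p}\prod_{t\in
G[p]}\delta(x+_{F}t)$. Both $\psi_{G[p]}(\delta)$ and $\prod_{t\in
G[p]}\delta(x+_{F}t)$ are invariant under translation by $G[p]$, so their ratio
is $\Gamma([p](x))$ for an invertible power series $\Gamma$. Differentiating, we
get
\[
\partial^{p-2}\lambda=p^{p-3}(\partial^{p-2}\log\Gamma)([p](x))
-\tfrac1p\Tr\bigl(\partial^{p-2}\log\Delta\bigr).
\]
The first term is integral, and it is constant modulo $(p,v_{1},x^{p^{2}})$.

On power series in $\nu$, the derivation $\partial$ acts as $-b$ times the
invariant derivation of $G/H$, which has the form
$(1+O(\nu^{p-1}))\,d/d\nu$. By \eqref{eqdefect},
\[
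\partial^{p-2}\log\Delta=(-b)^{p-2}\bigl((p-1)!\,\kappa\,\nu+O(b\,\nu^{p})\bigr).
\]
Lemma~\ref{lemtrace} and \eqref{eqPx} now show that, apart from its constant
term,
\[
\partial^{p-2}\lambda\equiv v_{2}^{-1}[b^{3}]\bigl(\kappa\cdot(x^{p}-bx)\bigr)
=v_{2}^{-1}(\kappa_{3}x^{p}-\kappa_{2}x)
\]
modulo $(p,v_{1},x^{p+1})$.

Finally, the image of $y$ in the $K$-theory of $\CP^{p^{3}}$ is a finite sum
$\sum c_{i}(\mathcal L^{i}-1)$ with $c_{i}\in\bZ_{(p)}$ and $\sum ic_{i}=\pm1$.
Replacing $\mathcal L$ with $\mathcal L^{i}$ replaces $x$ with $[i](x)$, which
is $ix$ modulo $(v_{1},x^{p^{2}})$. This multiplies the expression above by $i$
modulo $p$, and the lemma follows.
\end{proof}

\section{Vanishing of the Defect}\label{seczero}

We now prove the following theorem. Together with Theorem~\ref{thmnonzero}, it
proves Theorem~\ref{thmkey}, and so Theorems~\ref{mainring} and~\ref{mainalg}.

\begin{thm}\label{thmzero}
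If there is an $E_{5}$ map $MX\to E$ whose underlying map of spectra factors
through $\phi$, then $\kappa_{2}=\kappa_{3}=0$.
\end{thm}

Fix such a map, and let $o\colon MX\to R$ be its composite with $E\to R$. We
also have the commutative map $o_{\infty}\colon MX\to MU\to R$. These two maps
differ by a based map $B^{5}X\to B^{5}SL_{1}R$. Looping once and applying
$\ell$, we obtain a loop map
\[
\Omega^{\infty}\Sigma^{2p+2}BP=B^{4}X\to B^{4}SL_{1}R\to\Omega^{\infty}\Sigma^{4}R,
\]
and so a natural \emph{homomorphism}
\[
\Theta\colon\widetilde{BP}{}^{2p+2}(Y)\to\tilde R^{4}(Y)
\]
for based spaces $Y$. The additivity of $\Theta$ is our only use of the fifth
delooping.

For $h\in\widetilde{BP}{}^{2}(\CP^{p^{3}})$, consider the four-fold suspension
of $\eps h\in\widetilde{BP}{}^{q}(Y_{0})$. We write the value of $\Theta$ on it
as the four-fold suspension of $\eps\theta(h)$. Then $\eps\theta(h)$ is the
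logarithm of the ratio of the Thom classes that $o$ and $o_{\infty}$ assign to
the bundle defined by $\eps h$.

The orientation $x$ gives a third Thom class for this bundle. Both this class
and the one defined by $o$ come from $A$-cohomology. Their ratio is therefore
the image of a unit $1+\eps g(h)\in A^{0}(Y_{0})$, which is natural in $h$, and
\begin{equation}\label{eqtheta}
\eps\theta(h)=\ell(\delta(\eps h))+\ell(1+\eps g(h)).
\end{equation}
The coefficient of $x^{i}$ in $g(h)$ has degree $2(i+p-2)$, so it vanishes
unless $i\equiv1$ modulo $p-1$.

In $BP^{*}(\CP^{\infty})$, the $p$-series is congruent modulo $p$ to the formal
sum of the $v_{j}y^{p^{j}}$. We can therefore write
\begin{equation}\label{eqr}
[p](y)\equiv v_{1}y^{p}+r\pmod p,
\end{equation}
where $r$ is divisible by $y^{p^{2}}$ and has coefficients in the ideal
$(v_{2},v_{3},\dotsc)$.

\begin{lem}\label{lemrel}
We have $\theta(y)\circ[p]\equiv\theta(r)$ modulo $(p,v_{1})$.
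\end{lem}

\begin{proof}
Let $Y=\CP^{p}\sma\CP^{p^{3}}$, and write $y_{1}$ and $y_{2}$ for the
orientation classes of the two factors. On the first factor, $[p](y_{1})\equiv
v_{1}y_{1}^{p}$ modulo $p$. By \eqref{eqr}, we have
\[
y_{1}^{p}\cdot[p](y_{2})\equiv[p](y_{1})\cdot y_{2}^{p}+y_{1}^{p}\cdot r(y_{2})
\pmod p
\]
in $\widetilde{BP}{}^{2p+2}(Y)$. We apply $\Theta$, which preserves this
congruence because it is additive.

The first term on the right is the pullback of $y_{1}y_{2}^{p}$ along the $p$-th
power map of $\CP^{p}$. By \eqref{eqpseries}, that map induces zero on $\tilde
R^{*}(\CP^{p})/(p,v_{1})$. By naturality, $\Theta$ of this term is zero modulo
$(p,v_{1})$.

The other two terms are pulled back along the collapse map from $Y$ to
$S^{2p}\sma\CP^{p^{3}}=\Sigma^{4}Y_{0}$, which is injective on $R$-cohomology
modulo $(p,v_{1})$. Thus $\theta([p](y))\equiv\theta(r)$. By naturality in the
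second factor, $\theta([p](y))=\theta(y)\circ[p]$.
\end{proof}

We evaluate the two sides of this congruence separately. The evaluation depends
on the sparseness of $\bar A$. The generators $v_{2}$ and $v_{3}$ have degrees
$(p+1)q$ and $(p^{2}+p+1)q$, and so
\begin{equation}\label{eqsparse}
\bar A_{jq}=0\qquad\text{for }j=1,\ 2,\ p+2,\ p+3,\ p^{2}+p+2.
\end{equation}

\begin{lem}\label{lemleft}
We have $\theta(y)\equiv\pm v_{2}^{-1}(\kappa_{3}x^{p}-\kappa_{2}x)$ modulo
$(p,v_{1},x^{p+1})$.
\end{lem}

\begin{proof}
By \eqref{eqtheta} and Lemmas~\ref{lemlinear} and~\ref{lemdelta}, it suffices to
show that for $g=g(y)=\sum g_{i}x^{i}$, both $g$ and $[b^{3}]P(g)$ vanish modulo
$(p,v_{1},x^{p+1})$.

The coefficients $g_{1}$ and $g_{p}$ have degrees $q$ and $2q$, so they are
scalar multiples of $v_{1}$ and $v_{1}^{2}$. This gives the statement for $g$.
By \eqref{eqlow}, $P(g_{1})$ and $P(g_{p})$ are scalar multiples of $v_{2}b$ and
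$v_{2}^{2}b^{2}$. They contribute multiples of $[b^{2}]P(x)$ and
$[b^{1}]P(x)^{p}$ to $[b^{3}]P(g)$. The first of these vanishes by \eqref{eqPx},
and the second vanishes modulo $p$. The remaining terms have $i\geq 2p-1$, and
by \eqref{eqorder} they have order in $x$ greater than $p$.
\end{proof}

\begin{lem}\label{lemright}
The coefficients of $x^{p^{2}}$ and $x^{p^{3}}$ in $\theta(r)$ are zero in $\bar
R$.
\end{lem}

\begin{proof}
The class $r$ maps to zero in $ku$-cohomology, so the bundle defined by $\eps r$
is trivial and $\delta(\eps r)=1$. Since $r$ restricts to zero on
$\CP^{p^{2}-1}$, we have
\[
g(r)=\sum_{i\geq p^{2}}g_{i}x^{i},\qquad g_{i}\in A_{*}.
\]
By \eqref{eqtheta} and Lemma~\ref{lemlinear}, $\theta(r)\equiv
g(r)-v_{2}^{-1}[b^{3}]P(g(r))$ modulo $(p,v_{1})$. The coefficients $g_{p^{2}}$
and $g_{p^{3}}$ have degrees $(p+2)q$ and $(p^{2}+p+2)q$, so they vanish in
$\bar A$ by \eqref{eqsparse}. It remains to check that
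$[b^{3}]P(g_{i})P(x)^{i}$ vanishes modulo $x^{p^{3}+1}$ for every $i$.

For $i=p^{2}$, we have $P(x)^{i}=x^{p^{3}}$ modulo $(p,b^{4})$, and $g_{i}$ is a
linear combination of $w_{1}w_{2}$ and $w_{1}^{p+2}$. By \eqref{eqlow},
\[
P_{3}(w_{1}w_{2})=w_{2}P_{2}(w_{2})=0\qquad\text{and}\qquad
P_{3}(w_{1}^{p+2})=0.
\]
For $i=p^{2}+p-1$, the coefficient $g_{i}$ has degree $(p+3)q$. It vanishes in
$\bar A$, so $P(g_{i})$ is divisible by $b$. By \eqref{eqorder}, the term has
order at least $pi-2(p-1)>p^{3}$. For $i\geq p^{2}+2(p-1)$, the term has order
at least $pi-3(p-1)>p^{3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmzero}]
By Lemma~\ref{lemleft} and \eqref{eqpseries}, we have
\[
\pm\,\theta(y)\circ[p]\equiv-\kappa_{2}x^{p^{2}}
+\bigl(v_{2}^{p-1}\kappa_{3}-v_{2}^{-1}v_{3}\kappa_{2}\bigr)x^{p^{3}}
\quad\text{modulo }(p,v_{1},x^{p^{3}+1}).
\]
By Lemmas~\ref{lemrel} and~\ref{lemright}, both coefficients are zero. The first
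gives $\kappa_{2}=0$. Since $v_{2}$ is a unit in $\bar R$, the second then gives
$\kappa_{3}=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ando} M. Ando, \emph{Isogenies of formal group laws and power
operations in the cohomology theories $E_{n}$}, Duke Math. J. \textbf{79}
(1995).

\bibitem{AHR} M. Ando, M. J. Hopkins, and C. Rezk, \emph{Multiplicative
orientations of $KO$-theory and of the spectrum of topological modular forms},
preprint, 2010.

\bibitem{AHS} M. Ando, M. J. Hopkins, and N. P. Strickland, \emph{The sigma
orientation is an $H_{\infty}$ map}, Amer. J. Math. \textbf{126} (2004).

\bibitem{AB} O. Antol\'in-Camarena and T. Barthel, \emph{A simple universal
property of Thom ring spectra}, J. Topol. \textbf{12} (2019).

\bibitem{BM1} M. Basterra and M. A. Mandell, \emph{Homology of $E_{n}$ ring
spectra and iterated $THH$}, Algebr. Geom. Topol. \textbf{11} (2011).

\bibitem{BM2} M. Basterra and M. A. Mandell, \emph{The multiplication on $BP$},
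J. Topol. \textbf{6} (2013).

\bibitem{BHLS} R. Burklund, J. Hahn, I. Levy, and T. M. Schlank,
\emph{$K$-theoretic counterexamples to Ravenel's telescope conjecture},
arXiv:2310.17459.

\bibitem{BSY} R. Burklund, T. M. Schlank, and A. Yuan, \emph{The chromatic
Nullstellensatz}, arXiv:2207.09929.

\bibitem{CM} S. G. Chadwick and M. A. Mandell, \emph{$E_{n}$ genera}, Geom.
Topol. \textbf{19} (2015).

\bibitem{Cohen} F. R. Cohen, \emph{The homology of $\mathcal C_{n+1}$-spaces,
$n\geq 0$}, in The Homology of Iterated Loop Spaces, Lecture Notes in Math. 533,
Springer, 1976.

\bibitem{Hahn} J. Hahn, \emph{On the Bousfield classes of $H_{\infty}$-ring
spectra}, arXiv:1612.04386.

\bibitem{HW} J. Hahn and D. Wilson, \emph{Redshift and multiplication for
truncated Brown--Peterson spectra}, Ann. of Math. (2) \textbf{196} (2022).

\bibitem{H-L} M. Hill and T. Lawson, \emph{Automorphic forms and cohomology
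theories on Shimura curves of small discriminant}, Adv. Math. \textbf{225}
(2010).

\bibitem{JN} N. Johnson and J. Noel, \emph{For complex orientations preserving
power operations, $p$-typicality is atypical}, Topology Appl. \textbf{157}
(2010).

\bibitem{Lawson} T. Lawson, \emph{Secondary power operations and the
Brown--Peterson spectrum at the prime $2$}, Ann. of Math. (2) \textbf{188}
(2018).

\bibitem{HA} J. Lurie, \emph{Higher Algebra}, 2017.

\bibitem{Ramzi} M. Ramzi, \emph{Separability in homotopical algebra},
arXiv:2305.17236.

\bibitem{RW} D. C. Ravenel and W. S. Wilson, \emph{The Hopf ring for complex
cobordism}, J. Pure Appl. Algebra \textbf{9} (1977).

\bibitem{Rezk} C. Rezk, \emph{The units of a ring spectrum and a logarithmic
cohomology operation}, J. Amer. Math. Soc. \textbf{19} (2006).

\bibitem{Senger} A. Senger, \emph{The Brown--Peterson spectrum is not
$E_{2(p^{2}+2)}$ at odd primes}, arXiv:1710.09822.

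\bibitem{Wilson} W. S. Wilson, \emph{The $\Omega$-spectrum for Brown--Peterson
cohomology, Part I}, Comment. Math. Helv. \textbf{48} (1973).

\end{thebibliography}

\end{document}
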